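\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}
\begin{flushleft}
{\LARGE\bf Cut times and Riccati equations: the singular set for Mayer's problem and the Ambrose conjecture}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
For a smooth optimal control problem with strongly convex velocity sets, the value function is smooth along an extremal until the cut time, and its Hessian solves a Riccati equation. We prove two results on what happens where this description ends. First, for Mayer's problem, the time during which an extremal stays optimal is a semiconcave function of its endpoint. It follows that the set where the value function is not smooth has locally finite measure of codimension one, and that the Riemannian cut time is semiconcave. Second, we prove the conjecture of Ambrose (1956) in every dimension: a complete simply connected Riemannian manifold is determined by the parallel transport of curvature along the geodesics issuing from one point. It is enough to know the Riccati equation along each of them up to the first conjugate time.

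\begin{flushleft}
{\bf Keywords:} Mayer problem, cut locus, conjugate points, Riccati equation, Ambrose conjecture.\\
{\bf MSC Subject classifications:} 49L25, 34A60, 53C20, 53C22.
\end{flushleft}

\section{Introduction}
Let $M$ be a manifold of dimension $n$, for instance $\R^n$, and let $V(t_0,x_0)$ be the value of the Mayer problem
\begin{equation}\label{Mayer}
\text{minimize }\phi(x(T))\quad\text{subject to}\quad \dot x(t)\in F(x(t)),\quad x(t_0)=x_0 .
\end{equation}
With $H(x,p)=\max_{v\in F(x)}\langle p,v\rangle$, the function $V$ is the viscosity solution of
\begin{equation}\label{HJB}
-V_t+H(x,-V_x)=0,\qquad V(T,\cdot)=\phi .
\end{equation}
Where $V$ is smooth, it is described by the solutions $(x_z,p_z)$ of the Hamiltonian system that end at $(z,-\nabla\phi(z))$. Its gradient along $x_z$ is $-p_z$, and its Hessian is given by a matrix Riccati equation. Cannarsa, Frankowska and Scarinci \cite{CFS} extended these sensitivity relations to sub- and superjets. They also proved that, for $C^2$ data, $V(t,\cdot)$ is of class $C^2$ around any optimal trajectory that has a nonzero dual arc and starts at a point of proximal subdifferentiability. See \cite{CaF,CSc} for related results.

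This description stops at the \emph{cut time} $\tau(z)$, before which $x_z$ is no longer optimal. The difficulty is that $\tau(z)$ may be a conjugate time. The solution of the Riccati equation then blows up, and the flow of extremals may have an infinitely degenerate singularity. This paper addresses two questions for which such points cannot be avoided.

1. How regular is the cut time, and how large is the set where $V$ is not smooth?

2. Do the Riccati equations along the extremals determine the global picture, including which extremals meet and where they stop being optimal?

Concerning the first question, the closure of the singular set is known to be countably rectifiable for various smooth problems, see \cite{CS}. Finiteness of its measure is more delicate. It follows from Lipschitz continuity of the cut time, which was proved by Itoh and Tanaka \cite{IT} for Riemannian distances and by Li and Nirenberg \cite{LN} for Finsler distances. Castelpietra and Rifford \cite{CR} gave another proof, and showed that the \emph{conjugate} time is semiconcave. Whether the \emph{cut} time is semiconcave was left open. Figalli, Rifford and Villani \cite{FRV} obtained a positive answer for surfaces under a convexity assumption on the focal locus.

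We answer this question for Mayer's problem. Suppose that the data are smooth and the sets $F(x)$ are strongly convex. Then, away from the critical levels of $\phi$, the function $\min\{T-\tau,S\}$ is locally semiconcave for every $S>0$ (Theorem~\ref{cut}). Away from the same levels, $V$ is smooth outside a closed set of locally finite $n$-dimensional measure in space-time (Theorem~\ref{sing}). The semiconcavity of the cut time on every complete Riemannian manifold is a special case (Corollary~\ref{riem}).

We study the second question in its classical case, the minimum time problem in which the sets $F(x)$ are the unit balls of a Riemannian metric. The value function is then the distance from a point $x_0$. In a parallel orthonormal frame along the geodesic $\gamma_v(t)=\exp_{x_0}(tv)$, the Riccati equation reads
\begin{equation}\label{Ric}
\dot R+R^2+K_v(t)=0,\qquad K_v(t)=\Rm(\cdot,\dot\gamma_v(t))\dot\gamma_v(t),
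\end{equation}
where $\Rm$ is the curvature tensor. By a theorem of Cartan, the matrices $K_v(t)$ determine the metric near $x_0$. Ambrose \cite{Am} proved that a complete simply connected manifold is determined by the parallel transport of curvature along the \emph{broken} geodesics from $x_0$, and asked whether unbroken geodesics suffice. The positive answer is known as the Ambrose conjecture.

For analytic metrics the conjecture follows by analytic continuation. For smooth surfaces, Hebda \cite{H87} reduced it to a regularity property of the cut time, which was then established by Hebda \cite{H94} and Itoh \cite{It}. This is how our two questions came to be linked. In higher dimensions the conjecture has been proved for generic metrics by Hebda \cite{H10}, and by Angulo \cite{An} with a different method in dimension three. To the best of our knowledge, the general case has remained open for every $n\ge3$.

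Our main result, Theorem~\ref{ambrose}, proves the Ambrose conjecture for all smooth metrics in all dimensions. Its hypothesis is weaker than that of Ambrose: only the matrices $K_v(t)$ are prescribed, and only before the first conjugate time.

The proofs of the two results are independent, but they share one feature. Neither analyzes the singularities of the flow of extremals. Both compare extremals with trajectories that are not extremal. For the cut time, we transplant a competitor from one extremal to its neighbors and normalize the difference of the costs. For the Ambrose conjecture, let $\kappa(r)$ be the largest mismatch between the curvatures of two manifolds along \emph{arbitrary} paths of length at most $r$. Using Yomdin's method of semialgebraic approximation \cite{YC}, we deform any such path into a geodesic by a homotopy of width $O(\eta^{-1/2})$ that adds at most $\eta$ to the length. This leads to
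\[
\kappa(r)\le C\eta^{-1/2}\int_0^{r+2\eta}\kappa(s)\,ds\qquad\text{for all small }\eta>0 .
\]
Although the integral extends beyond $r$, this inequality forces $\kappa=0$.

Section 2 contains the assumptions and two lemmas. Section 3 treats the cut time and the singular set of $V$. The Ambrose conjecture is proved in Section 4, which uses only Sections 2.1 and 2.3.

\section{Preliminaries}
\subsection{Notation and basic facts}
Smooth means $C^\infty$, and $M$ is a connected smooth manifold without boundary, of dimension $n\ge2$. The positive constants $c,C$ may change from line to line. We write $\hat p=p/|p|$, and $\mathcal H^n$ is the $n$-dimensional Hausdorff measure.

A function $g$ is \emph{locally semiconvex} if near each point, in coordinates, $g+C|\cdot|^2$ is convex for some $C$. It is \emph{locally semiconcave} if $-g$ is locally semiconvex. Such functions are locally Lipschitz. Suppose that there are $C,r>0$ such that every point $z$ of an open ball admits a vector $\xi$ with
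\begin{equation}\label{support}
g(z+h)\ge g(z)+\langle\xi,h\rangle-C|h|^2\qquad\text{for }|h|\le r .
\end{equation}
Then $g$ is locally semiconvex in that ball, since $g+C|\cdot|^2$ is locally a supremum of affine functions.

\subsection{Differential inclusions and main assumptions}
Here and in Section 3 we regard $M$ as a closed submanifold of some $\R^N$, and identify covectors with tangent vectors by the Euclidean product. The sets $F(x)\subset T_xM$ are nonempty, compact and convex. The Hamiltonian $H(x,p)$ is defined for $p\in\R^N$ and depends only on the component of $p$ tangent to $M$ at $x$. We assume the following.
\begin{itemize}
\item[(H1)] Where this component is nonzero, $H$ is smooth and $\nabla^2_{pp}H$ has rank $n-1$.
\item[(H2)] For every compact $K\subset M$ and $S>0$, the trajectories of $\dot x\in F(x)$ of duration at most $S$ that meet $K$ lie in one compact set.
\end{itemize}
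On $\R^n$, (H2) follows from linear growth of $F$. Assumption (H1) says that the sets $F(x)$ form a smooth family of convex bodies with positively curved boundaries. The vector $f(x,p)=\nabla_pH(x,p)$ is the point of $F(x)$ at which $\langle p,\cdot\rangle$ is maximal. Locally uniformly in $x$,
\begin{equation}\label{strong}
\langle q,f(x,q)-f(x,p)\rangle\ge c\,|q-p|^2\qquad\text{for all unit vectors }p,q\in T_xM .
\end{equation}

Let $\phi$ be smooth. Fix an open interval $I$ containing no critical value of $\phi$, and put $Z=\phi^{-1}(I)$. For $z\in Z$, let $(x_z,p_z)$ be the trajectory of the Hamiltonian flow of $H$ on $T^*M$ with
\[
x_z(T)=z,\qquad p_z(T)=-\nabla\phi(z).
\]
By (H2) and homogeneity, it is defined for all times and $p_z$ never vanishes. Multiplying the covector by a positive constant does not change the projection of a Hamiltonian trajectory. Hence $z$ is a smooth function of $(t,x_z(t),\hat p_z(t))$.

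We use the following standard facts, see \cite{AS,CFS,CS}. Optimal trajectories exist, $V$ is locally Lipschitz, and the dynamic programming principle holds. By the maximum principle, an optimal trajectory that ends at $z\in Z$ is a restriction of $x_z$. The \emph{cut time} is
\[
\tau(z)=\inf\{t\le T:\ V(t,x_z(t))=\phi(z)\}\in[-\infty,T].
\]
Thus $x_z$ is optimal on $[t,T]$ if and only if $t\ge\tau(z)$.

We use smooth maps $\theta:\R\to\R^N$ as open-loop controls. Set
\[
J(t,y;\theta)=\phi(x(T)),\qquad\text{where }\ \dot x(s)=f(x(s),\theta(s)),\quad x(t)=y,
\]
whenever this solution exists between the times $t$ and $T$. We allow $t>T$. If $\theta$ depends smoothly on parameters, then $J$ is smooth in all variables on its open domain. Moreover,
\begin{equation}\label{transport}
\partial_tJ+\langle\nabla_yJ,f(y,\theta(t))\rangle=0,\qquad J(t,y;\theta)\ge V(t,y)\ \text{ for }t\le T .
\end{equation}

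\begin{lemma}\label{open}
Let $z\in Z$ and $t\in\R$. Then:
\begin{itemize}
\item[(i)] $J(t,x_z(t);p_z)=\phi(z)$ and $\nabla_yJ(t,x_z(t);p_z)=-p_z(t)$;
\item[(ii)] $\partial_\lambda J(t,x_z(t);\theta_\lambda)=0$ at $\lambda=0$, for every smooth family $\theta_\lambda$ with $\theta_0=p_z$.
\end{itemize}
\end{lemma}
\begin{proof}
The control $p_z$ generates $x_z$. The function $(x,p)\mapsto\langle p,f(x,p_z(s))\rangle$ is at most $H$, with equality at $(x_z(s),p_z(s))$. So the two have the same differential there. Hence $p_z$ solves the adjoint equation of the vector field $f(\cdot,p_z(s))$, and (i) follows. By variation of constants, the derivative in (ii) equals
\[
-\int_t^T\partial_\lambda\big|_{\lambda=0}\langle p_z(s),f(x_z(s),\theta_\lambda(s))\rangle\,ds .
\]
The integrand is zero, because the inner product is maximal at $\lambda=0$.
\end{proof}

\subsection{Sublevel sets of smooth functions}
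The following facts from semialgebraic geometry can be found in \cite[Chapter 4]{YC}.

\begin{theorem}\label{semialg}
For all $d,m$ there is a constant $C(d,m)$ with the following property. If $P$ is a polynomial of degree at most $m$ on $\R^d$, then $\{P\le0\}\cap[0,1]^d$ has at most $C(d,m)$ connected components. Any two points of one component can be joined inside it by a curve of length at most $C(d,m)$.
\end{theorem}

The sublevel sets of a smooth function need not satisfy uniform bounds of this kind. There is a substitute if the level may be raised slightly. The proof uses Yomdin's device of replacing the function by Taylor polynomials on small cubes.

\begin{lemma}\label{short}
Let $X$ be a Riemannian manifold, $K\subset X$ a compact set, and $\alpha>0$. Let $\mathcal E$ be a family of smooth functions on $X$ whose derivatives of each order are uniformly bounded on compact sets. There is $C>0$ such that the following holds for all $E\in\mathcal E$, $a\in\R$ and $\delta\in(0,1]$. Any two points of a connected subset of $K\cap\{E\le a\}$ can be joined in $\{E\le a+\delta\}$ by a piecewise smooth curve of length at most $C\delta^{-\alpha}$.
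\end{lemma}
\begin{proof}
Let $d=\dim X$ and fix an integer $m\ge d/\alpha$. Cover $K$ by finitely many closed coordinate cubes. Divide them into closed cubes $B$ of side comparable to $\delta^{1/m}$, so small that $E$ differs on $B$ by at most $\delta/4$ from its Taylor polynomial $P_B$ of degree $m-1$. There are at most $C\delta^{-\alpha}$ such cubes, with $C$ independent of $E$. The sets $S_B=B\cap\{P_B\le a+\delta/4\}$ satisfy
\[
B\cap\{E\le a\}\subset S_B\subset\{E\le a+\delta/2\}.
\]
By Theorem~\ref{semialg}, the components of all the sets $S_B$ form a family of at most $C\delta^{-\alpha}$ compact sets. This finite family covers the given connected set. So the two given points are linked by a chain of distinct members of the family, each meeting the next.

Again by Theorem~\ref{semialg}, each member of the chain can be crossed by a curve of length at most $C$. We obtain a curve in $\{E\le a+\delta/2\}$ of length at most $C\delta^{-\alpha}$. A sufficiently fine inscribed geodesic polygon has the required properties.
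\end{proof}

\section{Regularity of the cut time and of the value function}
Throughout this section we assume (H1) and (H2).

\subsection{Semiconvexity of the cut time}
If two extremals $x_{z_0}$ and $x_{z_1}$ meet, then the second is a competitor of the first. To get a competitor of a nearby extremal $x_z$, we add $p_{z_1}-p_{z_0}$ to its control. The resulting change of cost is
\[
\Phi(t,z;z_0,z_1)=J\big(t,x_z(t);\,p_z+p_{z_1}-p_{z_0}\big)-\phi(z).
\]
By \eqref{transport},
\begin{equation}\label{test}
t\le T\ \text{ and }\ \Phi(t,z;z_0,z_1)<0\quad\Longrightarrow\quad t<\tau(z).
\end{equation}
The next lemma shows that $\Phi/|z_1-z_0|^2$ obeys estimates that do not degenerate as $z_1\to z_0$, which is what happens at a conjugate point. A similar two-point quotient describes the inscribed radius of a Euclidean hypersurface in the work of Andrews \cite{And}.

\begin{lemma}\label{two}
Let $\mathcal K\subset\R\times Z\times Z$ be a compact set of triples $(t_0,z_0,z_1)$ with $x_{z_0}(t_0)=x_{z_1}(t_0)$. There are $c,C,r>0$ such that, for every triple in $\mathcal K$:
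\begin{itemize}
\item[(i)] $\Phi(t,z;z_0,z_1)$ is defined for $|t-t_0|+|z-z_0|\le r$, and its derivatives in $(t,z)$ of order at most two are bounded there by $C|z_1-z_0|^2$;
\item[(ii)] $\partial_t\Phi(t_0,z_0;z_0,z_1)\ge c\,|z_1-z_0|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The domain of $\Phi$ is open. It contains all points with $z_1=z_0$, where the trajectory defining $J$ is $x_z$. It also contains the points $(t_0,z_0;z_0,z_1)$ given by $\mathcal K$, where that trajectory is $x_{z_1}$.

By Lemma~\ref{open}, $\Phi$ and its differential in $z_1$ vanish identically on $\{z_1=z_0\}$. The same is therefore true of all derivatives of $\Phi$ in $(t,z)$. Taylor's formula in $z_1$ gives (i) when $|z_1-z_0|$ is smaller than a fixed constant. For the other triples, (i) follows from compactness.

Put $y=x_{z_0}(t_0)$ and $p_i=p_{z_i}(t_0)$. By \eqref{transport}, Lemma~\ref{open}(i) applied to $z_1$, and \eqref{strong},
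\[
\partial_t\Phi(t_0,z_0;z_0,z_1)=\langle p_1,f(y,p_1)-f(y,p_0)\rangle\ge c\,|\hat p_1-\hat p_0|^2 .
\]
Since $z_i$ is a smooth function of $(t_0,y,\hat p_i)$, we have $|z_1-z_0|\le C|\hat p_1-\hat p_0|$. This proves (ii).
\end{proof}

\begin{theorem}\label{cut}
For every $S>0$, the function $\tau_S=\max\{\tau,T-S\}$ is locally semiconvex on $Z$. Equivalently, $\min\{T-\tau,S\}$ is locally semiconcave.
\end{theorem}
\begin{proof}
Let $B\subset Z$ be a compact coordinate ball. We verify \eqref{support} for $\tau_S$ at every $z_0\in B$, with uniform constants. If $\tau(z_0)\le T-S$, we can take $\xi=0$. So suppose that $\tau(z_0)>T-S$.

Fix a compact interval $I'\subset I$ whose interior contains $\phi(B)$, and set
\[
\mathcal K=\{(t,z,z')\in[T-S,T]\times B\times\phi^{-1}(I'):\ x_z(t)=x_{z'}(t)\}.
\]
This set is compact by (H2). Take $t_0<\tau(z_0)$ close to $\tau(z_0)$, and let $z_1$ be the endpoint of an optimal trajectory starting from $x_{z_0}(t_0)$ at time $t_0$. Then
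\[
\phi(z_1)=V(t_0,x_{z_0}(t_0))<\phi(z_0),
\]
and $\phi(z_1)\in I'$ by continuity of $V$. Hence $z_1\ne z_0$ and $(t_0,z_0,z_1)\in\mathcal K$.

Consider
\[
\Psi(t,z)=\frac{\Phi(t,z;z_0,z_1)}{|z_1-z_0|^2}.
\]
We have $\Psi(t_0,z_0)<0$. By Lemma~\ref{two}, there is a ball around $(t_0,z_0)$ on which $\partial_t\Psi\ge c$ and the $C^2$ norm of $\Psi$ is at most $C$. Its radius and the constants $c,C$ depend only on $\mathcal K$ and the chart. Set
\[
\xi=-\frac{\nabla_z\Psi(t_0,z_0)}{\partial_t\Psi(t_0,z_0)},\qquad t(h)=t_0+\langle\xi,h\rangle-C_1|h|^2 ,
\]
with $C_1$ to be chosen. The vector $\xi$ is uniformly bounded, and $|t(h)-t_0|\le(|\xi|+1)|h|$ if $C_1|h|\le1$. Taylor's formula gives
\[
\Psi(t(h),z_0+h)<(C_2-cC_1)|h|^2
\]
for small $h$, where $C_2$ is uniform and does not depend on $C_1$. We choose $C_1=C_2/c$. Then $\Psi(t(h),z_0+h)<0$ for $|h|\le r_1$, with a uniform $r_1>0$.

Since $t_0<T$, $\Psi$ is increasing in $t$, and $\Psi$ vanishes for $t=T$, we must have $t(h)<T$. By \eqref{test},
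\[
\tau(z_0+h)\ge t_0+\langle\xi,h\rangle-C_1|h|^2\qquad\text{for }|h|\le r_1 .
\]
Letting $t_0\uparrow\tau(z_0)$ along a sequence for which $\xi$ converges, we obtain \eqref{support}.
\end{proof}

\begin{corollary}\label{riem}
Let $M$ be a complete Riemannian manifold and $x_0\in M$. For a unit vector $v\in T_{x_0}M$, let $t_{\rm cut}(v)=\sup\{t:d(x_0,\gamma_v(t))=t\}$. Then $\min\{t_{\rm cut},S\}$ is semiconcave on the unit sphere for every $S>0$. In particular, $t_{\rm cut}$ is semiconcave if $M$ is compact.
\end{corollary}
\begin{proof}
Let $F(x)$ be the unit ball of $T_xM$. Take $\delta>0$ with $4\delta$ less than the injectivity radius at $x_0$. Let $\chi$ be smooth and nondecreasing, constant near $0$ and on $[4\delta,\infty)$, and equal to the identity on $[\delta,3\delta]$. Put $\phi=\chi(d(x_0,\cdot))$ and $I=(\delta,3\delta)$. Then
\[
V(t,x)=\chi\big(\max\{d(x_0,x)-(T-t),0\}\big).
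\]
For $z=\gamma_v(2\delta)$ we have $x_z(t)=\gamma_v(2\delta+T-t)$. Hence $t_{\rm cut}(v)=2\delta+T-\tau(z)$, and Theorem~\ref{cut} applies.
\end{proof}

\subsection{The singular set of the value function}
Define
\[
D=\{(t,x):t<T,\ V(t,x)\in I\},\qquad
\Sigma=D\cap\{(\tau(z),x_z(\tau(z))):z\in Z,\ \tau(z)>-\infty\}.
\]
That $\Sigma$ is the set where $V$ is not smooth is a statement of classical type, and we include a proof for completeness. The new point is the bound on its measure.

\begin{theorem}\label{sing}
The set $\Sigma$ is closed in $D$. The function $V$ is smooth on $D\setminus\Sigma$, and is not of class $C^2$ near any point of $\Sigma$. Moreover, $\mathcal H^n(\Sigma\cap K)<\infty$ for every compact $K\subset D$.
\end{theorem}
\begin{proof}
By (H2), $\Sigma\cap K$ is contained in the image of a compact subset of $Z$ under the map $z\mapsto(\tau_S(z),x_z(\tau_S(z)))$, for large $S$. This map is locally Lipschitz by Theorem~\ref{cut}, which gives the last assertion.

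The same theorem shows that $U=\{(t,z):\tau(z)<t<T\}$ is open. Put $G(t,z)=(t,x_z(t))$. Suppose that $(t,z_0)\in U$ and that $x_{z_1}$, with $z_1\ne z_0$, is also optimal from $G(t,z_0)$. Then $\Phi(\cdot,z_0;z_0,z_1)$ vanishes at $t$, with positive derivative by Lemma~\ref{two}. It is negative just before $t$, which contradicts \eqref{test}. So the optimal trajectory from a point of $G(U)$ is unique, and $G$ is a bijection from $U$ onto $D\setminus\Sigma$.

We claim that $G$ is a local diffeomorphism on $U$. Otherwise there are $(t,z)\in U$ and a smooth curve $z_\lambda$, passing through $z$ with nonzero velocity at $\lambda=0$, such that $x_{z_\lambda}(t)=y+O(\lambda^2)$, where $y=x_z(t)$. Write
\[
g(s,\lambda)=J(s,x_z(s);p_{z_\lambda})-\phi(z)=\lambda^2g_2(s)+O(\lambda^3).
\]
By optimality, $g_2\ge0$ near $t$. Lemma~\ref{open}(ii), applied to $z_\lambda$, gives $\partial_\lambda g(t,\lambda)=O(\lambda^2)$. So $g_2(t)=0$.

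Let $p^\lambda$ be the component of $p_{z_\lambda}(t)$ tangent to $M$ at $y$. Lemma~\ref{open}(i) gives $\nabla_yJ(t,y;p_{z_\lambda})=-p^\lambda+O(\lambda^2)$. As in Lemma~\ref{two}, we get
\[
\partial_sg(t,\lambda)\ge c\,|\hat p^\lambda-\hat p^0|^2-C|\lambda|^3,\qquad
|z_\lambda-z|\le C\big(|\hat p^\lambda-\hat p^0|+\lambda^2\big).
\]
Thus $g_2'(t)>0$, a contradiction. The claim follows. Hence $D\setminus\Sigma$ is open, and $V$ is smooth there because $V(G(t,z))=\phi(z)$.

Finally, suppose that $V$ is $C^2$ near $(t,x)\in D$, and let $x_z$ be optimal from $(t,x)$. Then $\nabla_xV(t,x)=-p_z(t)\neq0$. By \eqref{HJB}, $V$ is constant along the trajectories of the feedback $f(\cdot,-\nabla_xV)$ near $(t,x)$. So $x_z$ has an optimal extension to earlier times, and $\tau(z)<t$. Therefore $(t,x)\notin\Sigma$.
\end{proof}

\begin{example}
Let $\dot x=h(x)+g(x)u$ on $\R^n$, with $|u|\le1$, where $h,g$ are smooth with linear growth and $g(x)$ has rank $n$. This is the model system of \cite{CFS}. Its Hamiltonian $\langle p,h(x)\rangle+|g(x)^*p|$ satisfies (H1), and (H2) holds. Semiconcavity cannot be improved to differentiability: the function $t_{\rm cut}$ of a flat square torus has corners.
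\end{example}

\section{Riccati equations and the Ambrose conjecture}
From now on $M$ and $\bar M$ are complete connected smooth Riemannian manifolds of dimension $n$, and lengths refer to their metrics. Fix $x_0\in M$, $\bar x_0\in\bar M$ and a linear isometry $A_0:T_{x_0}M\to T_{\bar x_0}\bar M$. For $v\in T_{x_0}M$, put
\[
\gamma_v(t)=\exp_{x_0}(tv),\qquad\bar\gamma_v(t)=\exp_{\bar x_0}(tA_0v),\qquad A_v(t)=\bar P_t\circ A_0\circ P_t^{-1},
\]
where $P_t$ and $\bar P_t$ are the parallel transports along these geodesics. For $|v|=1$, let $t_{\rm conj}(v)\in(0,\infty]$ be the first conjugate time along $\gamma_v$.

\begin{theorem}\label{ambrose}
Suppose that $M$ is simply connected and that
\begin{equation}\label{hyp}
A_v(t)\big(\Rm(w,\dot\gamma_v)\dot\gamma_v\big)=\overline{\Rm}\big(A_v(t)w,\dot{\bar\gamma}_v\big)\dot{\bar\gamma}_v
\end{equation}
for all unit vectors $v$, all $t\in[0,t_{\rm conj}(v))$ and all $w\in T_{\gamma_v(t)}M$. Then there is a Riemannian covering $\iota:M\to\bar M$ with $\iota(x_0)=\bar x_0$ and $d\iota_{x_0}=A_0$. If $\bar M$ is also simply connected, then $\iota$ is an isometry.
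\end{theorem}

Condition \eqref{hyp} says that the two manifolds have the same Riccati equations \eqref{Ric} before the first conjugate time. The hypothesis of the Ambrose conjecture is that $A_v(t)$ carries $\Rm$ to $\overline{\Rm}$ for all $v$ and $t$, and this implies \eqref{hyp}. The proof occupies the rest of the section.

\subsection{Deforming a path into a geodesic}
A \emph{path} is a piecewise smooth map $\sigma:[0,1]\to M$ with $\sigma(0)=x_0$. Its length is $L(\sigma)$. We call a geodesic path \emph{stable} if it has no conjugate time in the open interval $(0,1)$.

An \emph{elementary deformation} is a family of paths $\sigma_s$, $s\in[a,b]$, with a common endpoint, such that $\sigma_s(t)$ is smooth on $[a,b]\times[t_{i-1},t_i]$ for each interval of a fixed partition of $[0,1]$. Its \emph{width} is
\[
\int_a^b\max_t|\partial_s\sigma_s(t)|\,ds .
\]
A \emph{deformation} is a finite sequence of elementary ones, in which each starts from the last path of the previous one, up to monotone reparameterization. Its width is the sum of their widths. This is a variant of the width of a homotopy used by Nabutovsky and Rotman \cite{NR}.

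\begin{proposition}\label{deform}
For every $\rho>0$ there is $C>0$ with the following property. Let $\sigma$ be a smooth path of constant speed and length $r\le\rho$, and let $\eta\in(0,1]$. Then $\sigma$ can be deformed into a stable geodesic, through paths of length at most $r+\eta$, by a deformation of width at most $C\eta^{-1/2}$.
\end{proposition}
\begin{proof}
Let $B$ be the closed ball of radius $\rho+2$ around $x_0$. Fix $k\ge2$ so that $(\rho+2)/\sqrt k$ is less than half of the infimum of the injectivity radius on $B$. For $y=(y_1,\dots,y_{k-1})\in M^{k-1}$ and $x\in M$, set $y_0=x_0$, $y_k=x$ and
\[
E(y,x)=k\sum_{i=1}^kd(y_{i-1},y_i)^2 .
\]
The sublevel sets of $E$ are compact. On $\{E<(\rho+2)^2\}$, all the points $y_i$ lie in $B$, and $d(y_{i-1},y_i)<(\rho+2)/\sqrt k$. So on this set $E$ is smooth, and the geodesic polygon $\sigma_{y,x}$ with $\sigma_{y,x}(i/k)=y_i$ depends smoothly on $(y,x)$. By the Cauchy--Schwarz inequality,
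\begin{equation}\label{LE}
L(\sigma_{y,x})^2\le E(y,x).
\end{equation}

\emph{Step 1: reduction to a polygon.} Let $t_i=i/k$. For $s\in[0,1]$, replace each arc $\sigma|_{[t_{i-1},t_{i-1}+s/k]}$ by the minimizing geodesic between its endpoints, and keep the rest of $\sigma$. Parameterize the resulting $2k$ arcs affinely over fixed intervals. This is an elementary deformation through paths of length at most $r$. Since $|\dot\sigma|\le\rho$, its width is bounded by a constant independent of $\sigma$. Up to reparameterization it goes from $\sigma$ to $\sigma_{y,x}$, where $y_i=\sigma(t_i)$ and $x=\sigma(1)$. As $d(y_{i-1},y_i)\le r/k$, we have $E(y,x)\le r^2$.

\emph{Step 2: choice of the geodesic.} Put $a=r^2+\eta^2/2$. Let $\mathcal C$ be the connected component of $y$ in $\{E(\cdot,x)\le a\}$, and let $y'$ minimize $E(\cdot,x)$ on the compact set $\mathcal C$. Since $E(y',x)\le r^2<a$, a small ball around $y'$ lies in $\mathcal C$. So $y'$ is a local minimum of $E(\cdot,x)$. By \cite[Theorem 16.2]{Mi}, $\sigma_{y',x}$ is an unbroken geodesic of index zero. By the Morse index theorem \cite[Theorem 15.1]{Mi}, it is stable.

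\emph{Step 3: a short curve from $y$ to $y'$.} Let $\chi$ be a smooth nondecreasing function that is the identity up to $(\rho+1)^2+1$ and is constant beyond $(\rho+1)^2+2$. Then $\chi\circ E$ is smooth on all of $M^k$. Up to the level $(\rho+1)^2$, it has the same sublevel sets as $E$. Apply Lemma~\ref{short} with
\[
X=M^{k-1},\quad K=B^{k-1},\quad\mathcal E=\{\chi\circ E(\cdot,x):x\in B\},\quad\alpha=\tfrac14,\quad\delta=\tfrac12\eta^2 .
\]
We obtain a piecewise smooth curve $y(s)$ from $y$ to $y'$, of length at most $C\eta^{-1/2}$, along which $E(y(s),x)\le r^2+\eta^2$. By \eqref{LE}, the polygons $\sigma_{y(s),x}$ have length at most $r+\eta$. By compactness of $\{E\le(\rho+1)^2\}$, we have $|\partial_s\sigma_{y(s),x}(t)|\le C|\dot y(s)|$. So these polygons form a deformation of width at most $C\eta^{-1/2}$.
\end{proof}

\subsection{Propagation of flatness from geodesics to all paths}
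The next result holds for any nonlinear connection. Let $\pi:Q\to M$ be a smooth submersion, and let $\mathcal D$ be a smooth \emph{horizontal} distribution, that is, $TQ=\mathcal D\oplus\ker d\pi$. Fix $q_0\in\pi^{-1}(x_0)$. We assume:
\begin{itemize}
\item[(C)] every path has a horizontal lift starting from $q_0$, and for each $\rho$ the lifts of the paths of length at most $\rho$ lie in one compact subset of $Q$.
\end{itemize}
Let $q(\sigma)$ be the endpoint of the lift of $\sigma$. The \emph{curvature} $\Omega_q(v,w)$ is the vertical component at $q$ of the bracket of the horizontal lifts of two vector fields extending $v,w\in T_{\pi(q)}M$. It is a smooth tensor. We fix any Riemannian metric on $Q$. The operator norm $|\Omega_q|$ is then a locally Lipschitz function of $q$. Define
\begin{align*}
\kappa(r)&=\sup\{|\Omega_{q(\sigma)}|:\ \sigma\text{ is a path},\ L(\sigma)\le r\},\\
\varepsilon(r)&=\sup\{|\Omega_{q(\gamma)}|:\ \gamma\text{ is a stable geodesic},\ L(\gamma)\le r\}.
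\end{align*}
Both functions are nondecreasing, and they are finite by (C).

\begin{lemma}\label{variation}
For every $\rho>0$ there is $C>0$ such that, for every elementary deformation through paths of length at most $\rho$,
\[
\Big|\frac{d}{ds}\,q(\sigma_s)\Big|\le C\,\max_t|\partial_s\sigma_s(t)|\int_0^{L(\sigma_s)}\kappa(r)\,dr .
\]
\end{lemma}
\begin{proof}
Let $q_s(t)$ be the lift of $\sigma_s$, and let $Y(t)$ be the vertical component of $\partial_sq_s(t)$. Then $Y$ is continuous and piecewise smooth, and $Y(0)=0$. Since the endpoint of $\sigma_s$ is fixed, $Y(1)=\frac d{ds}q(\sigma_s)$.

Take local coordinates $(x,u)$ on $Q$ in which $\pi(x,u)=x$. Horizontal curves solve $\dot u=\sum_i\Gamma_i(x,u)\dot x^i$, and $Y=\partial_su-\sum_j\Gamma_j\partial_sx^j$. Differentiating in $t$, we find
\[
\dot Y=\sum_i\dot x^i(\partial_u\Gamma_i)Y+\sum_{i,j}\big(\partial_j\Gamma_i-\partial_i\Gamma_j+(\partial_u\Gamma_i)\Gamma_j-(\partial_u\Gamma_j)\Gamma_i\big)\,\dot x^i\,\partial_sx^j .
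\]
The last sum is $\Omega(\partial_s\sigma_s,\dot\sigma_s)$. The lifts lie in a fixed compact set, so for almost every $t$
\[
\frac d{dt}|Y|\le C|\dot\sigma_s|\,|Y|+|\Omega_{q_s(t)}|\,|\dot\sigma_s|\,|\partial_s\sigma_s| .
\]
Let $\ell(t)$ be the length of $\sigma_s|_{[0,t]}$. After reparameterization this restriction is itself a path, so $|\Omega_{q_s(t)}|\le\kappa(\ell(t))$. Gronwall's lemma gives
\[
|Y(1)|\le e^{C\rho}\max_t|\partial_s\sigma_s(t)|\int_0^1\kappa(\ell(t))\,\dot\ell(t)\,dt ,
\]
which is the assertion.
\end{proof}

\begin{theorem}\label{flat}
Assume (C). For every $\rho>0$ there is $C>0$ such that
\begin{equation}\label{holder}
\kappa(r)\le C\,\varepsilon(\rho)^{1-r/\rho}\qquad\text{for }0\le r<\rho .
\end{equation}
In particular, if $\Omega_{q(\gamma)}=0$ for every stable geodesic $\gamma$, then $\Omega_{q(\sigma)}=0$ for every path $\sigma$. If in addition $M$ is simply connected, then $\pi$ has a smooth horizontal section through $q_0$.
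\end{theorem}
\begin{proof}
Write $\varepsilon=\varepsilon(\rho)$. We first show that, for $\eta\in(0,1]$ and $0\le r\le\rho-2\eta$,
\begin{equation}\label{key}
\kappa(r)\le\varepsilon+C\eta^{-1/2}\int_0^{r+2\eta}\kappa(s)\,ds ,
\end{equation}
with $C$ independent of $r$ and $\eta$.

Let $\sigma$ be a smooth path of constant speed and length at most $r+\eta$. Proposition~\ref{deform} deforms it into a stable geodesic $\gamma$ through paths of length at most $r+2\eta$. By Lemma~\ref{variation}, the points $q(\sigma)$ and $q(\gamma)$ are joined by a curve of length at most $C\eta^{-1/2}\int_0^{r+2\eta}\kappa$. This curve lies in the compact set given by (C) for the length $\rho$. Since $|\Omega|$ is locally Lipschitz and $|\Omega_{q(\gamma)}|\le\varepsilon$, the right side of \eqref{key} bounds $|\Omega_{q(\sigma)}|$.

As $n\ge2$, every path is a $W^{1,1}$ limit of smooth immersed paths, and these can be reparameterized with constant speed. Both $L(\sigma)$ and $q(\sigma)$ are continuous under $W^{1,1}$ convergence. So the same bound holds for all paths of length at most $r$. This proves \eqref{key}.

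Now introduce the finite quantity
\[
m=\sup_{0\le r\le\rho}e^{-r/\eta}\kappa(r).
\]
For $r\le\rho-2\eta$, the integral in \eqref{key} is at most $m\eta e^{2+r/\eta}$. Hence
\[
e^{-r/\eta}\kappa(r)\le\varepsilon+Ce^2\eta^{1/2}m\le\varepsilon+\frac m2 ,
\]
provided that $\eta\le\eta_0$, where $\eta_0\in(0,1]$ is fixed so that $Ce^2\eta_0^{1/2}\le1/2$. For the remaining $r\in[0,\rho]$ we have $e^{-r/\eta}\kappa(r)\le e^{2-\rho/\eta}\kappa(\rho)$. Therefore $m\le2\varepsilon+e^{2-\rho/\eta}\kappa(\rho)$, that is,
\[
\kappa(r)\le e^{r/\eta}\big(2\varepsilon+e^{2-\rho/\eta}\kappa(\rho)\big)\qquad\text{for }0\le r\le\rho,\quad0<\eta\le\eta_0 .
\]
If $\varepsilon=0$, we let $\eta\to0$ and get $\kappa(r)=0$ for $r<\rho$. If $0<\varepsilon\le e^{-\rho/\eta_0}$, we choose $\eta$ with $e^{-\rho/\eta}=\varepsilon$ and get \eqref{holder}. For larger $\varepsilon$, \eqref{holder} holds with $C=\kappa(\rho)e^{\rho/\eta_0}$.

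Finally, suppose that $\kappa\equiv0$ and that $M$ is simply connected. Any two paths with the same endpoint are, after reparameterization, smooth and smoothly homotopic with fixed ends. By Lemma~\ref{variation}, $q(\sigma)$ then depends only on $\sigma(1)$, and so it defines a section of $\pi$ through $q_0$. Prolonging a fixed path by short radial geodesics shows that this section is smooth. It sends every path to its horizontal lift, so it is horizontal.
\end{proof}

\subsection{Construction of the isometry}
We apply Theorem~\ref{flat} to the control system that describes $M$ rolling on $\bar M$ without slipping or twisting. For this system and its relation to the theorem of Ambrose, see \cite{CK}.

\begin{proof}[Proof of Theorem~\ref{ambrose}]
Let $Q$ be the manifold of triples $(x,\bar x,A)$, where $A:T_xM\to T_{\bar x}\bar M$ is a linear isometry. Put $\pi(x,\bar x,A)=x$ and $q_0=(x_0,\bar x_0,A_0)$. Call a curve in $Q$ horizontal if $\dot{\bar x}=A\dot x$ and $A$ maps parallel vector fields along $x(\cdot)$ to parallel vector fields along $\bar x(\cdot)$. These conditions define a smooth horizontal distribution $\mathcal D$.

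Along a horizontal curve, $x(\cdot)$ and $\bar x(\cdot)$ have the same length. Since both manifolds are complete and $O(n)$ is compact, (C) holds. The lift of $\gamma_v$ is $(\gamma_v,\bar\gamma_v,A_v)$.

We check that $\Omega$ vanishes along this lift for $|v|=1$ and $0<t<t_{\rm conj}(v)$. This is Cartan's local argument. By \eqref{hyp}, the Jacobi equations along $\gamma_v$ and $\bar\gamma_v$ coincide on $[0,t]$ in corresponding parallel frames. Hence
\[
d(\exp_{\bar x_0})_{tA_0v}\circ A_0=A_v(t)\circ d(\exp_{x_0})_{tv}.
\]
The vectors $tv$ under consideration form an open set, on which $\exp_{x_0}$ is a local diffeomorphism. Using its local inverse at $tv$, we see that
\[
\psi=\exp_{\bar x_0}\circ A_0\circ\exp_{x_0}^{-1}
\]
is a local isometry near $\gamma_v(t)$, with differential $A_v(t)$ at that point. Local isometries preserve parallel transport. So $x\mapsto(x,\psi(x),d\psi_x)$ is an integral manifold of $\mathcal D$ through $(\gamma_v(t),\bar\gamma_v(t),A_v(t))$, and $\Omega$ vanishes there.

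By continuity, $\Omega$ also vanishes at $t=0$, and at $t=t_{\rm conj}(v)$ when this time is finite. Thus $\Omega_{q(\gamma)}=0$ for every stable geodesic $\gamma$.

Theorem~\ref{flat} now gives a horizontal section $x\mapsto(x,\iota(x),A(x))$ through $q_0$, defined on all of $M$. Horizontality implies $d\iota_x=A(x)$, so $\iota$ is a local isometry. A local isometry from a complete manifold to a connected one is a covering map \cite[Chapter 1]{CE}. If $\bar M$ is simply connected, this covering is an isometry.
\end{proof}

\begin{remark}
When both manifolds are simply connected, $\iota\circ\gamma_v=\bar\gamma_v$ for all $v$. So the equations \eqref{Ric} determine the cut times and the pairs of geodesics that meet. This answers the second question of the Introduction in the Riemannian case. We make no claim for general velocity sets.
\end{remark}

\begin{remark}
The number of derivatives used in Step 3 of Proposition~\ref{deform} grows with the dimension $n(k-1)$ of the space of polygons, and hence with $\rho$. For this reason the proof requires $C^\infty$ metrics, which is the usual setting of the conjecture. It does not cover metrics of a fixed finite smoothness.
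\end{remark}

\end{document}
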